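\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sx}{\mathsf x}
\newcommand{\sv}{\mathsf v}
\newcommand{\sB}{\mathsf B}
\newcommand{\jv}{\langle v\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Non uniqueness for the Landau equation]{Existence and non uniqueness of classical solutions for the inhomogeneous Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Cauchy problem for the spatially inhomogeneous Landau equation on the three dimensional torus, with hard, Maxwellian or moderately soft potentials ($-2<\gamma\leq1$). First, we construct local classical solutions for continuous data having one vacuum point. Then we show that they are not unique. For a dense set of H\"older continuous data there is a continuum of bounded classical solutions, all of which obey the local conservation laws and the entropy identity. In particular, renormalized solutions are not unique for these potentials, and vacuum cannot be allowed in the known uniqueness theorems for H\"older data. The data are built from infinitely many cold beams, each one close to a singular solution. One solution keeps the fine structure of all the beams, while in another one this structure is smoothed out.
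\end{abstract}

\maketitle

\section{Introduction}
We are concerned with the Cauchy problem for the Landau equation
\begin{equation}\label{eq}
\left\{
\begin{array}{l}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\\
f(0)=f_0,
\end{array}
\right.
\end{equation}
where $f(t,x,v)\geq0$, $x\in\T^3=(\R/2\pi\mathbb Z)^3$, $v\in\R^3$, and
$$
Q(f,f)=\nabla_v\cdot\int_{\R^3}a(v-v_*)\big(f_*\nabla f-f\nabla f_*\big)\,dv_*,\qquad a(z)=|z|^{\gamma}\big(|z|^2I-z\otimes z\big).
$$
The potential is called hard if $0<\gamma\leq1$, Maxwellian if $\gamma=0$ and moderately soft if $-2<\gamma<0$. We assume throughout that
$$-2<\gamma\leq1.$$
The collision operator can then be written as
\begin{equation}\label{nondiv}
Q(f,f)=A[f]:D^2_vf+c[f]f,\qquad A[f]=a*_vf,\quad c[f]=2(\gamma+3)|\cdot|^\gamma*_vf .
\end{equation}
Thus \eqref{eq} is a heat equation in the velocity, whose diffusion matrix is produced by the gas itself and vanishes in vacuum. What is known about uniqueness depends on the data, and there are three regimes.\\

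{\sc Smooth data:} for rapidly decaying data in high order Sobolev spaces, local existence and uniqueness are due to Henderson, Snelson and Tarfulea \cite{HST1} when $\gamma<0$, and to Chaturvedi \cite{Ch} when $\gamma\geq0$. Vacuum is allowed. Near a Maxwellian the solution is global, see Guo \cite{Guo}.\\

{\sc Bounded data:} under a mild positivity assumption, classical solutions exist locally in time, by \cite{HST2} for $\gamma<0$ and by Snelson and Taylor \cite{ST} for $\gamma\geq0$. The same papers prove uniqueness when $f_0$ is H\"older continuous and has no vacuum, in the sense that for some $m,\varrho,R>0$,
\begin{equation}\label{novac}
\forall x\quad\exists\, v_x\in B(0,R)\quad\mbox{such that}\quad f_0(x,\cdot)\geq m\ \mbox{ on }B(v_x,\varrho).
\end{equation}
Henderson and Wang \cite{HW} weakened the regularity assumption, still under \eqref{novac}.\\

{\sc Data of finite mass, energy and entropy:} following DiPerna and Lions \cite{DL} and Lions \cite{Li}, Villani \cite{Vi} constructed global renormalized solutions with a defect measure. Their uniqueness is a long standing open problem. Gismondi, Golding and Novack \cite{GGN}, who studied an isotropic model, recently conjectured that it fails for a dense class of data, both for the Landau and for the Boltzmann equation. For the Boltzmann equation with hard spheres, non uniqueness of renormalized solutions was obtained in \cite{OA}. We know of no previous example for \eqref{eq}.\\

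For the semilinear heat equation there is a well known route to non uniqueness, due to Ni and Sacks \cite{NiSa}. One builds a singular solution which escapes the smoothing effect, and then a second solution with the same data which undergoes it. Ibrahim, Jrad, Majdoub and Saanouni \cite{IJMS} adapted this idea to exponential nonlinearities in the plane. They split the data into a regular part and a small part concentrated at the singular point.

Our purpose is to disprove uniqueness for \eqref{eq}, in the second regime and hence in the third, by a construction which loosely resembles this one. The singular solutions are now the \emph{cold beams} $\rho(t,x)\delta(v-u(t,x))$ in free flight. Since $a(0)=0$ when $\gamma>-2$, a cold beam creates no diffusion on itself and is never smoothed. It does create a diffusion on any other beam which crosses it. We add to a regular datum an infinite sequence of slightly thickened cold beams accumulating at one point. Each beam is smoothed by the previous one precisely when the previous one has been smoothed. As there is no first beam, both possibilities occur.

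Two ideas are borrowed. Passing a perturbation from arbitrarily small scales up to a fixed scale is the mechanism of Palasek \cite{Pa} for a dyadic Navier--Stokes model. For the Euler equations, see Coiculescu \cite{Co} and Hou, Qin, Song and Zhang \cite{HQSZ}. As in \cite{HQSZ}, we perturb a finite chain at its finest scale and then pass to the limit. The representation of $f$ by a backward diffusion, which is our main tool, was used in \cite{HST1} to prove lower bounds.\\

Section 2 contains the statements, and Section 3 the known results that we use. Solutions are constructed in Section 4. Non uniqueness is proved in Section 5.\\

We write $\jv=(1+|v|^2)^{1/2}$, and $|x|$ is the distance from $x$ to $0$ in $\T^3$. The symbols $\lesssim$, $\gtrsim$ and $\approx$ denote inequalities up to constant factors. We fix a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

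\section{Main results}
We work with the following notion of solution.
\begin{defi}\label{def}
A classical solution of \eqref{eq} on $[0,T]$ is a continuous function $f$ on $[0,T]\times\T^3\times\R^3$ such that $0\leq f\leq Ce^{-\jv}$ and $f(0)=f_0$, and such that for $t>0$ the derivatives $\nabla_vf$, $D_v^2f$, $(\partial_t+v\cdot\nabla_x)f$ are continuous and satisfy the equation pointwise.
\end{defi}
By Lemma \ref{phys} below, a classical solution is a renormalized solution without defect measure. It conserves mass, momentum and energy locally, and it satisfies the entropy identity.

The first statement is an existence result. It is essentially contained in \cite{HST2,ST}. We prove it because the second theorem relies on the particular approximation used in the proof.
\begin{thm}\label{Exist}
Let $f_0$ be continuous, with $0\leq f_0\leq Ke^{-2\jv^2}$ and $f_0(x,v)>0$ for $x\neq0$. Then \eqref{eq} has a classical solution on $[0,T]$, where $T>0$ depends only on $\gamma$ and $K$.
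\end{thm}

Our main result is the following.
\begin{thm}\label{Main}
Let $-2<\gamma\leq1$. Let $g$ be a smooth function with bounded derivatives such that
\begin{equation}\label{g}
0<g(x,v)\leq K_0\,e^{-1/|x|}e^{-2\jv^2}\quad\mbox{for }x\neq0 .
\end{equation}
There exist $T>0$ and a datum $f_0\geq g$ with the following properties.
\begin{enumerate}
\item[1)] The function $f_0-g$ has compact support. It belongs to $C^\alpha$ for every $\alpha<1$ and to $H^s$ for every $s<2$, and it can be taken arbitrarily small in any one of these spaces.
\item[2)] The problem \eqref{eq} has a continuum of classical solutions on $[0,T]$. If $\gamma<0$, they are $C^\infty$ for $t>0$.
\item[3)] Two of these solutions differ on every interval $[0,t]$, $t>0$.
\end{enumerate}
\end{thm}

\begin{rem}
These data are dense in the nonnegative cone of $L^1(\jv^2dx\,dv)$. Indeed, for $0\leq F\in C_c^\infty$ and small $\kappa>0$, one may take
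$$
g=\exp\Big(-\kappa\Big/\sum_{j=1}^3(1-\cos x_j)\Big)\big(F+\kappa e^{-2\jv^2}\big).
$$
So the non uniqueness conjectured in \cite{GGN} holds for the Landau equation with $-2<\gamma\leq1$. Moreover $f_0$ satisfies \eqref{novac} outside any neighborhood of $x=0$. A single vacuum point is thus enough to destroy uniqueness for H\"older data.
\end{rem}

Let us describe the proof of Theorem \ref{Main}. The $n$-th beam lies very close to the plane $x_1=0$. It crosses beam $n+1$ at time $2^{-n}$ and beam $n-1$ at time $2^{1-n}$. We cut a thin slit out of it in phase space. At time $2^{1-n}$ this slit has become an empty layer in physical space, and beam $n-1$ is focused so as to fly inside that layer. If the slit of beam $n+1$ is empty, beam $n$ meets almost no gas there, and its own slit stays empty. If the slit of beam $n+1$ has been filled, beam $n$ diffuses, and its slit is filled in turn. Beam $n$ is much denser than beam $n+1$, but it is so cold that it cannot fill its own slit.

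One more ingredient is needed, because beam $n-1$ acts back on beam $n$ while they cross. Just before this crossing, we send beam $n$ through a smooth auxiliary cloud, called a screen. The screen spreads the velocities by a known Gaussian amount, which is much larger than this back reaction. It acts so late that the positions hardly change.

\begin{rem}
The proof uses $a(0)=0$ in an essential way. The range $\gamma\leq-2$, which contains the Coulomb case $\gamma=-3$, is not settled here.
\end{rem}

\section{Background material}
We begin with standard bounds on the coefficients (compare \cite{CSS}).
\begin{lem}\label{coef}
Let $0\leq\varphi(v)\leq Ke^{-\jv}$. Then, for $e\in\R^3$,
\begin{equation}\label{upA}
A[\varphi]e\cdot e\lesssim K\jv^\gamma\big(|e|^2+|v\times e|^2\big),\quad |\nabla_vA[\varphi]|\lesssim K\jv^2,\quad c[\varphi]\lesssim K\jv .
\end{equation}
If $\varphi\geq m$ on a ball $B(v_0,1/4)$ with $|v_0|\leq1$, then
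\begin{equation}\label{lowA}
A[\varphi]e\cdot e\gtrsim m\jv^\gamma\big(|e|^2+|v\times e|^2\big).
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{coef}]
We have $a(z)e\cdot e=|z|^\gamma|z\times e|^2$, and
$$\int|v-v_*|^k\langle v_*\rangle^2e^{-\langle v_*\rangle}dv_*\lesssim\jv^k\quad\mbox{for }k>-3.$$
This gives \eqref{upA}. The mean of $|(v-v_*)\times e|^2$ over $v_*\in B(v_0,1/4)$ is $|(v-v_0)\times e|^2$ plus a fixed positive multiple of $|e|^2$. This gives \eqref{lowA} for $|v|\geq3$. For $|v|\leq3$ it follows by compactness.
\end{proof}

\begin{lem}\label{phys}
Let $f$ be a classical solution. For $t>0$ it satisfies
$$(\partial_t+v\cdot\nabla_x)\Phi(f)=\Phi'(f)Q(f,f)\quad\mbox{for every }\Phi\in C^1,$$
and
$$
\partial_t\int f\phi\,dv+\nabla_x\cdot\int vf\phi\,dv=0\quad\mbox{for }\phi=1,\,v_j,\,|v|^2 .
$$
Moreover
$$
\iint f(t)\log f(t)\,dx\,dv+\int_0^t\!\!\int\mathcal D\,dx\,ds=\iint f_0\log f_0\,dx\,dv,
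$$
where $\mathcal D=\frac12\iint ff_*\,|a(v-v_*)^{1/2}(\nabla\log f-\nabla\log f_*)|^2dv\,dv_*$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{phys}]
The first identity is the chain rule along straight lines. Let $b=\operatorname{div}a=-2|z|^\gamma z$. Testing the equation with $\phi(v)\chi(|v|/R)$ and letting $R\to\infty$ produces the source term
$$\iint ff_*\big(a(v-v_*):D^2\phi+2b(v-v_*)\cdot\nabla\phi\big)\,dv\,dv_*.$$
For the above choices of $\phi$, it vanishes after symmetrization in $v,v_*$.

Next take $\Phi(f)=(f+\kappa)\log(f+\kappa)-\kappa\log\kappa$. The same cut-off gives
$$
\Big[\iint\Phi(f)\Big]_0^t=\int_0^t\!\!\iint\Big(c[f]\big(f\Phi'(f)-\Phi(f)\big)-\frac{A[f]\nabla f\cdot\nabla f}{f+\kappa}\Big).
$$
Here $|\Phi(f)|\lesssim\sqrt f$ and $0\leq f\Phi'-\Phi\leq f$. We let $\kappa\to0$ by dominated and monotone convergence. In particular $\int A[f]\nabla f\cdot\nabla f/f\,dv$ is finite for almost every $(t,x)$. At such a point $\iint a\nabla f\cdot\nabla f_*$ converges absolutely by the Cauchy--Schwarz inequality, and two integrations by parts show that it equals $\int c[f]f$. Expanding the square in $\mathcal D$ concludes the proof.
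\end{proof}

We need three regularity results. Set $\mathcal C_\varrho=(-\varrho^2,0]\times B(0,\varrho^3)\times B(0,\varrho)$.
\begin{thm}\label{reg}
Let $u$ be a smooth solution of $\partial_tu+v\cdot\nabla_xu=A:D_v^2u+cu$ in $\mathcal C_1$, where $\Lambda^{-1}I\leq A\leq\Lambda I$ and $|\nabla_vA|+|c|\leq\Lambda$.\\
{\bf a)} {\rm(\cite{GIMV})} There are $\alpha,C>0$, depending only on $\Lambda$, such that $\|u\|_{C^\alpha(\mathcal C_{1/2})}\leq C\|u\|_{L^\infty(\mathcal C_1)}$.\\
{\bf b)} {\rm(\cite{HS,IM})} If moreover the $C^\alpha$ norms of $A$ and $c$ are at most $\Lambda$, then the $C^{\alpha'}(\mathcal C_{1/4})$ norms of $\nabla_vu$ and $D_v^2u$ are at most $C\|u\|_{L^\infty(\mathcal C_1)}$, where $\alpha',C>0$ depend only on $\alpha$ and $\Lambda$.
\end{thm}
\begin{thm}[see \cite{HS}]\label{smooth}
Let $-2<\gamma<0$, and let $f$ be a bounded weak solution of the Landau equation on $[t_0,T]$ with a Gaussian upper bound in $v$. Assume that its mass, energy and entropy densities are bounded above, and that its mass density is bounded away from zero. Then $f$ is $C^\infty$ for $t>t_0$.
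\end{thm}

Lastly, we recall the exponential martingale inequality and the Dambis--Dubins--Schwarz theorem (see \cite[Chapters IV and V]{RY}).
\begin{lem}\label{mart}
Let $(Z_s)_{0\leq s\leq S}$ be a real continuous martingale for a filtration $(\mathcal F_s)$, with $Z_0=0$ and with bracket $\langle Z\rangle$.\\
{\bf a)} For $\lambda_1,\lambda_2>0$, we have $\Pp\big(\sup|Z|\geq\lambda_1,\ \langle Z\rangle_S\leq\lambda_2\big)\leq2e^{-\lambda_1^2/2\lambda_2}$.\\
{\bf b)} On an enlarged probability space, there are a filtration $(\mathcal G_s)$ with $\mathcal G_0\supset\mathcal F_0$ and a $(\mathcal G_s)$-Brownian motion $\sB$, such that $\langle Z\rangle_S$ is a $(\mathcal G_s)$-stopping time and $Z_S=\sB(\langle Z\rangle_S)$.
\end{lem}

\section{Classical solutions: proof of Theorem \ref{Exist}}
We regularize the coefficients, derive uniform bounds and pass to the limit.

\subsection{The approximate problem}
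Let $0<\delta<1/100$. Let $J$ be the convolution in $(t,x,v)$ with $\delta^{-7}j(\cdot/\delta)$, where $j$ is a smooth probability density supported in $(1,2)\times B(0,1)^2$. Functions are extended by zero to $t<0$. Let $F$ be smooth with bounded derivatives, and assume that $0\leq F\leq Ke^{-2\jv^2}$. We solve
\begin{equation}\label{app}
\partial_tf+v\cdot\nabla_xf=\sA:D_v^2f+\sfc f,\qquad f(0)=F,
\end{equation}
where
$$
\sA=\chi(\delta|v|)^2\big(JA[f]+\delta\jv^{-2}I\big),\qquad\sfc=\chi(\delta|v|)\,Jc[f].
$$
The coefficients up to time $t+\delta$ only depend on $f$ up to time $t$. The functions $\sA^{1/2}$ and $\sfc\geq0$ are smooth and compactly supported in $v$. So \eqref{app} is a succession of linear problems, and it has a smooth solution given by the Feynman--Kac formula (see \cite{Ku} for the smooth dependence on the starting point).

To state this formula, fix $(t,x,v)$. The \emph{path} issued from this point is the diffusion $(\sx_s,\sv_s)$, run backward from $s=t$ to $s=0$, with the following properties: $(\sx_t,\sv_t)=(x,v)$, $d\sx_s/ds=\sv_s$, and $\sv$ is a martingale in the reversed time with covariation $2\sA(s,\sx_s,\sv_s)|ds|$. Then
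\begin{equation}\label{FK}
f(t,x,v)=\E\Big[\exp\Big(\int_{\mathsf s}^t\sfc(s,\sx_s,\sv_s)\,ds\Big)f(\mathsf s,\sx_{\mathsf s},\sv_{\mathsf s})\Big]
\end{equation}
for $\mathsf s=0$, and for any backward stopping time $\mathsf s\in[0,t]$.

\subsection{Uniform bounds}
Let $\beta=2$ if $\gamma\leq0$, and $\beta=1$ if $\gamma>0$.
\begin{lem}\label{bounds}
There is $T\in(0,1]$, depending only on $\gamma$ and $K$, such that for $0<t\leq T$,
\begin{equation}\label{decay}
0\leq f\leq Ke^{-\jv^\beta}.
\end{equation}
Moreover, for each $x$ there is $v_0$ with $|v_0|\leq1$ such that
\begin{equation}\label{posit}
f(t,x,\cdot)\geq\tfrac12\min\{F(\tilde x,\tilde v):\ |\tilde x|\geq t/8,\ |\tilde v|\leq2\}\quad\mbox{on }B(v_0,1/4).
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{bounds}]
Let $\bar f=K\exp(-(2-t/T)\jv^\beta)$, and suppose that $f\leq\bar f$ up to a time $t_*<T$. Note that $JA[f]=A[Jf]$. Using \eqref{upA} with $e=v$ and the convexity of $\jv^\beta$, we get up to time $\min(t_*+\delta,T)$
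$$
\sA:D_v^2\bar f+\sfc\bar f\lesssim(K+1)\big(\jv^{\gamma+2\beta-2}+\jv\big)\bar f\lesssim(K+1)\jv^\beta\bar f .
$$
For small $T$ this is at most $\partial_t\bar f$. By It\^o's formula, $f\leq\bar f$ up to that time. So \eqref{decay} follows by induction.

Take $v_0=0$ if $|x|\geq t/2$, and $v_0=(1,0,0)$ otherwise. Then $|x-tv|\geq t/4$ for $v\in B(v_0,1/4)$. By Lemma \ref{mart} and after decreasing $T$, the path satisfies $\sup_s|\sv_s-v|\leq1/8$ with probability at least $1/2$. On that event $|\sx_0|\geq t/8$ and $|\sv_0|\leq2$. Now \eqref{FK} gives \eqref{posit}.
\end{proof}

\subsection{Passage to the limit}
Theorem \ref{Exist} follows from the next proposition, applied to smooth approximations of $f_0$ and with $2K$ in place of $K$.
\begin{prop}\label{limit}
Let $f^N$ solve \eqref{app} with parameters $\delta_N\to0$ and data $F_N\leq Ke^{-2\jv^2}$. Assume that $F_N\to f_0$ uniformly, and that $f_0>0$ for $x\neq0$. Then a subsequence of $(f^N)$ converges pointwise on $[0,T]\times\T^3\times\R^3$ to a classical solution of \eqref{eq}. If $\gamma<0$, this solution is $C^\infty$ for $t>0$.
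\end{prop}
\begin{proof}[Proof of Proposition \ref{limit}]
We first consider times bounded away from $0$, and large $N$. By Lemmas \ref{coef} and \ref{bounds},
$$\sA e\cdot e\approx\jv^\gamma(|e|^2+|v\times e|^2)\quad\mbox{for }|v|\leq1/\delta_N.$$
We use the change of variables of \cite{CSS}. Fix $(t_0,x_0,v_0)$ with $|v_0|\leq1/\delta_N-1$, and let $L$ be the positive matrix such that $|Le|^2=\langle v_0\rangle^\gamma(|e|^2+|v_0\times e|^2)$. Let $\varrho$ be a small multiple of $\langle v_0\rangle^{-10}$. The function
$$
u(t,x,v)=f^N\big(t_0+\varrho^2t,\ x_0+\varrho^2tv_0+\varrho^3Lx,\ v_0+\varrho Lv\big)
$$
solves the equation of Theorem \ref{reg} with coefficients $L^{-1}\sA L^{-1}$ and $\varrho^2\sfc$, and with $\Lambda$ independent of $N$ and $v_0$. The distortion of this change of variables is polynomial in $\langle v_0\rangle$. By part a) and \eqref{decay}, the $C^\alpha$ norm of $\chi(4\delta_N|v|)f^N$ on $\{|v-v_0|\leq1\}$ is at most $Ce^{-\langle v_0\rangle/2}$, with a fixed $\alpha$. The rest of $f^N$ contributes $O(\delta_N^{-C}e^{-1/(8\delta_N)})$ to the coefficients in $C^1_{loc}$. Hence $\sA$ and $\sfc$ are bounded in $C^\alpha_{loc}$.

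By part b), along a subsequence, $f^N$, $\nabla_vf^N$ and $D_v^2f^N$ converge locally uniformly in $t>0$. Call the limit $f$. By \eqref{decay} the coefficients converge to $A[f]$ and $c[f]$, so $f$ solves the equation for $t>0$.

Next let $|v|\leq R$, and stop the path when $|\sv_s-v|=t^{1/4}$. This happens with probability at most $C_Rt^{1/2}$. By \eqref{FK} and the continuity of $f_0$,
$$|f^N(t,x,v)-f_0(x,v)|\leq\|F_N-f_0\|_{L^\infty}+o(1)\quad\mbox{as }t\to0,$$
uniformly in $N$, $x$ and $|v|\leq R$. So $f$ is continuous up to $t=0$, with $f(0)=f_0$. If $\gamma<0$, the bounds \eqref{decay} and \eqref{posit} allow us to apply Theorem \ref{smooth} on every $[t_0,T]$ with $t_0>0$.
\end{proof}

\section{A chain of cold beams: proof of Theorem \ref{Main}}
We first construct the data. Then we prove upper bounds which are common to all our approximate solutions. Finally we show that the slits either all stay empty or are all filled, according to the state of the smallest one.

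Write $x=(x_1,x')$ and $v=(v_1,v')$, and identify $\R^2$ with $\C$. Set
$$\mu_n=2^{-n},\qquad r_n=2^{-n(n+1)/2}.$$
We often omit the index $n$. The other parameters of level $n$ are
\begin{equation}\label{par}
\begin{gathered}
h=\mu^7,\quad\theta=\mu^9,\quad G=\mu^{-16},\quad\sigma=\mu^{27},\quad\ell=\mu^{33},\\
\varepsilon=\mu^{120/(\gamma+2)}\leq\mu^{40},\qquad M=\frac{r}{\theta\ell\varepsilon^2}.
\end{gathered}
\end{equation}
Replacing $n$ by $n\pm1$ changes each power of $\mu$ by a constant factor, while $r_{n-1}=r/\mu$ and $r_{n+1}=\mu r/2$. We write $O(\mu^\infty)$ for a quantity which is $O(\mu^k)$ for every $k$. For instance $r=O(\mu^\infty)$.

We shall use the levels $n_0\leq n\leq N$ and a parameter $\lambda\in[0,1]$. Constants may depend on $\gamma$ and $g$, but never on $n_0$, $n$, $N$ or $\lambda$. All statements are made for $n_0$ large enough.

\subsection{The singular part of the data}
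The $n$-th beam follows the chord of the curve $t\mapsto(t^2,t^3)$ between the times $\mu$ and $2\mu$, namely
$$
X_n(t)=tu_n-(2\mu^2,6\mu^3),\qquad u_n=(3\mu,7\mu^2).
$$
Let $z_n=u_n-u_{n+1}=(\frac32\mu,\frac{21}4\mu^2)$. The $n$-th screen follows the line
$$Y_n(t)=X_{n-1}(t)+\mu\sigma z_{n-1}.$$
With $\tau=t/\mu$, we have
\begin{equation}\label{cross}
\begin{gathered}
X_n-X_{n+1}=\mu(\tau-1)z_n,\qquad X_{n-1}-X_n=\mu(\tau-2)z_{n-1},\\
Y_n-X_n=\mu(\tau-2+\sigma)z_{n-1}.
\end{gathered}
\end{equation}
These are the only three lines that $X_n$ meets.
\begin{lem}\label{lines}
Let $\bar\mu=\max(\mu_m,\mu_n)$. For all $t$, we have $|X_m(t)-X_n(t)|\gtrsim\bar\mu^3$ if $|m-n|\geq2$, and $|Y_m(t)-X_n(t)|\gtrsim\bar\mu^{30}$ if $m\neq n$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{lines}]
For the first bound we may assume that $\kappa=\mu_m/\mu_n\leq1/4$. Writing $X_n-X_m=(\Delta_2,\Delta_3)$, we compute
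$$
7\mu(1+\kappa)\Delta_2-3\Delta_3=2\mu^3(1-\kappa)(2-\kappa)(1-2\kappa)\geq\mu^3 .
$$
Since $|Y_m-X_{m-1}|\approx\mu_m^{29}$, the second bound follows, except for $m=n+2$. In that case $Y_m-X_n=\mu_m^{28}z_{n+1}-\mu(\tau-1)z_n$, and we use $|\det(z_n,z_{n+1})|/|z_n|\approx\mu^2$.
\end{proof}

In the direction $x_1$ we use the rescaled variables
$$
y=\frac{x_1}{\mu r},\qquad w=\frac{v_1}{r}.
$$
The following four quantities are constant along free trajectories:
\begin{equation}\label{inv}
\begin{aligned}
p&=x'-(t-\mu)v'-X_n(\mu),&\qquad q&=v'-u_n-i\mu^{-2}p,\\
\xi&=y-(\tau-1)w,&\eta&=y-(\tau-2)w.
\end{aligned}
\end{equation}
Note that $w=\eta-\xi$. We define the beam and the screen by
\begin{align*}
P_n^\lambda&=M\chi\Big(\frac{|p|}\ell\Big)\chi\Big(\frac{|q|}\varepsilon\Big)\chi\Big(\frac{|\xi|}\theta\Big)\chi(\mu|\eta|)\Big[1-(1-\lambda)\chi\Big(\frac{|\eta|}h\Big)\Big],\\
S_n&=\frac{r^2G^2\mu^{1-\gamma}}{\ell^4}\,\chi\Big(\frac{\mu^2|x-tv-(0,Y_n(0))|}{\ell}\Big)\chi\Big(\frac{|v-(0,u_{n-1})|}{\ell}\Big).
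\end{align*}
Both solve the free transport equation. The slit is the set $|\eta|\leq h$. It is empty for $\lambda=0$ and full for $\lambda=1$. The rotation $i\mu^{-2}p$ lets the beam widen between its two crossings without forming a caustic. On the support of $P_n^\lambda$ we have $|w|\leq3/\mu$, and $|x_1|+|v_1|=O(\mu^\infty)$ for $0\leq t\leq1$.

The datum and its truncations are
\begin{equation}\label{data}
\begin{aligned}
f_0&=g+\sum_{n\geq n_0}\big(P_n^0+S_n\big)\Big|_{t=0},\\
F_N^\lambda&=g+\Big(\sum_{n=n_0}^{N-1}P_n^0+P_N^\lambda+\sum_{n=n_0}^NS_n\Big)\Big|_{t=0}.
\end{aligned}
\end{equation}
\begin{lem}\label{datalem}
Assertion 1) of Theorem \ref{Main} holds, and $F_N^\lambda\to f_0$ uniformly in $(x,v,\lambda)$. Moreover
\begin{equation}\label{flat}
F_N^\lambda\leq(K_0+1)e^{-2\jv^2}\quad\mbox{and}\quad F_N^\lambda\leq C_k|x|^k\quad\mbox{for every }k .
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{datalem}]
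At $t=0$, the derivatives of $P_n^\lambda$ of order $j\leq2$ are bounded by $r^{1-j}\mu^{-C}$, and its support has measure at most $r^2\mu^{-C}$. By interpolation, its norms in $C^\alpha$ and $H^s$ are $O(r^{1-\alpha}\mu^{-C})$ and $O(r^{2-s}\mu^{-C})$. The $C^2$ norm of $S_n$ is at most $r^2\mu^{-C}$. All these bounds are summable in $n$, and the sums tend to $0$ as $n_0\to\infty$. Finally, both functions are $O(\mu^\infty)$ and are supported where $|x|\approx\mu^2$ and $|v|\leq1$. Together with \eqref{g}, this gives \eqref{flat}.
\end{proof}
We fix the time $T$ of Lemma \ref{bounds} with $K=K_0+1$, and we require $3\mu_{n_0}\leq T$.

We also need the tubes
$$
\cT_n^k=\big\{(t,x,v):\ |p|\leq k\ell,\ |q|\leq k\varepsilon,\ |x_1|+|v_1|\leq k\varepsilon\big\}.
$$
Set $\omega=1+i(\tau-1)/\mu$. By \eqref{inv},
\begin{equation}\label{pos}
x'-X_n(t)=\omega p+(t-\mu)q,\qquad v'-u_n=i\mu^{-2}p+q .
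\end{equation}
Hence, on $\cT_n^5$ and for $0\leq\tau\leq6$,
\begin{equation}\label{size}
|x-(0,X_n(t))|\lesssim\mu^{32},\qquad|v-(0,u_n)|\lesssim\mu^{31}.
\end{equation}
For fixed $(t,x)$, the quantity $q-\omega v'$ does not depend on $v$. Therefore
\begin{equation}\label{disc}
\{v':\ |q|\leq k\varepsilon\}\ \mbox{ is a disc of radius }\ k\varepsilon/|\omega|\leq k\varepsilon .
\end{equation}
This is the sense in which the beam is cold. Near $\tau=2$ the radius is $\approx\varepsilon\mu$.

\subsection{Free flight near the vacuum point}
From now on $f$ is the solution of \eqref{app} with datum $F_N^\lambda$ and with $\delta=\exp(-2^N)$. A \emph{component} of $f$ is the solution of the linear equation with the same coefficients $\sA,\sfc$, whose datum is a sum of some of the terms of $F_N^\lambda$. Components lie between $0$ and $f$, and they satisfy \eqref{FK}. We denote by $f_n$ and $f_n^S$ the components issued from the $n$-th beam and from the $n$-th screen, and we put $f_{n_0-1}=f_{N+1}=0$.

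Fix a level $n\in[n_0,N]$. A quantity is \emph{negligible} if it is $O(\exp(-c_0\mu^{-1/4}))$ for some $c_0>0$. It is then smaller than any fixed power of $r$. For example $\delta$ is negligible. By \eqref{decay}, so is the contribution of the velocities $|v_*|\geq\mu^{-1/4}$ to $A[f]$ and $c[f]$ at any $|v|\leq2\mu^{-1/4}$. We say that a property holds \emph{with overwhelming probability} (w.o.p.) if it fails on an event of negligible probability.

\begin{lem}\label{free}
Let $t\leq3\mu$, $|x|\leq\mu$ and $|v|\leq\mu^{-1/4}$. For every fixed $k$, the path issued from $(t,x,v)$ satisfies w.o.p.
\begin{equation}\label{straight}
\sup_{0\leq s\leq t}\big(|\sv_s-v|+|\sx_s-x-(s-t)v|\big)\leq\mu^k .
\end{equation}
Every component $\varphi$, with datum $\varphi_0$, satisfies
\begin{equation}\label{rep}
\E\varphi_0(\sx_0,\sv_0)\leq\varphi(t,x,v)\leq(1+O(\mu^\infty))\,\E\varphi_0(\sx_0,\sv_0)+\mbox{\rm negligible}.
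\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{free}]
Assume at first only that $|x|\leq\mu^{1/2}$, and stop the path when $|\sv_s-v|=1$. Until then $|\sA|\lesssim\mu^{-3/4}$, $\sfc\lesssim\mu^{-1/4}$ and $|\sx_s-x|\leq4\mu^{3/4}$. The brackets of the stopped velocity are $O(\mu^{1/4})$. By Lemma \ref{mart}, w.o.p. the path is not stopped. Then \eqref{FK} and \eqref{flat} give $f(t,x,v)=O(\mu^\infty)$.

It follows that $\sA$ and $\sfc$ are $O(\mu^\infty)$ on the set $t\leq3\mu$, $|x|\leq\frac12\mu^{1/2}$, $|v|\leq2\mu^{-1/4}$. If $|x|\leq\mu$, the stopped path remains in this set. A second use of Lemma \ref{mart} gives \eqref{straight}, and \eqref{FK} gives the upper bound in \eqref{rep}. The lower bound holds because $\sfc\geq0$.
\end{proof}

\begin{lem}\label{loc}
At the points considered in Lemma \ref{free}, the following hold.
\begin{enumerate}
\item[i)] If $|m-n|\leq1$, then $f_m\leq3M_m$, and $f_m$ is negligible outside $\cT_m^3$.
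\item[ii)] $f_n^S=S_n+r^2O(\mu^\infty)$.
\item[iii)] If $|x'-X_n(t)|\leq\mu^{31}$, then $f-f_{n-1}-f_n-f_{n+1}-f_n^S$ is negligible.
\end{enumerate}
\end{lem}
\begin{proof}[Proof of Lemma \ref{loc}]
Each $P_m^\lambda$ or $S_m$ has the same value at $(0,\sx_0,\sv_0)$ and at $(t,\sx_0+t\sv_0,\sv_0)$. By \eqref{straight}, the latter point is w.o.p. within $2\mu^k$ of $(t,x,v)$. The functions $p_m$, $q_m$ for $|m-n|\leq1$, and $r^{-2}S_n$, have Lipschitz constants at most $\mu^{-C}$. Taking $k$ large and using \eqref{rep}, we obtain i) and ii).

For any $m$ and $t\leq3\mu$, the functions $P_m^\lambda$ and $S_m$ are supported where $x'$ is within $C\bar\mu^{31}$ of $X_m(t)$ and of $Y_m(t)$ respectively. By Lemma \ref{lines}, all the beams and screens involved in the difference in iii) vanish at $(0,\sx_0,\sv_0)$ on the event \eqref{straight}. On that event $|\sx_0|\leq5\mu^{3/4}$, so $g(\sx_0,\sv_0)$ is negligible by \eqref{g}. This proves iii).
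\end{proof}

\subsection{Upper bounds}
We write $y(\tau)$, $w(\tau)$, $\xi(\tau)$, $\eta(\tau)$ for the values along a path at time $s=\mu\tau$, and $\bar\tau,\bar y,\bar w$ for the values at its starting point. Set $\nu=2\mu r^{-2}\sA_{11}$. By \eqref{inv}, the processes $w$, $\xi$ and $\eta$ are martingales in the reversed time, with respective brackets
\begin{equation}\label{brackets}
\int\nu\,d\tau,\qquad\int(\tau-1)^2\nu\,d\tau,\qquad\int(\tau-2)^2\nu\,d\tau .
\end{equation}
A path issued from $\cT_n^3$ with $\bar\tau\leq3$ stays in $\cT_n^4$ w.o.p., by \eqref{straight}. On $\cT_n^4$ and for $\tau\leq3$, Lemma \ref{loc} gives
\begin{equation}\label{split}
\nu=\nu^++\nu^0+\nu^-+\nu^S+O(\mu^\infty).
\end{equation}
Here $\nu^S=2\mu r^{-2}a_{11}*_vS_n$, and $\nu^+,\nu^0,\nu^-$ are the functions
$$2\mu r^{-2}J\big(a_{11}*_v(f_m\mathbf 1_{\cT_m^3})\big)\quad\mbox{for }m=n+1,\ n,\ n-1 .$$
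The operator $J$ moves points by a negligible distance, so only points of $\cT_n^5$ are involved. By \eqref{cross} and \eqref{size}, the functions $\nu^+$, $\nu^S$ and $\nu^-$ vanish for $\tau$ outside the respective intervals
$$
I^+:\ |\tau-1|\leq C\mu^{30},\qquad I^S:\ |\tau-2+\sigma|\leq C\mu^{29},\qquad I^-:\ |\tau-2|\leq C\mu^{30}.
$$
In these three terms the relative velocity is $(0,z_n)$ or $(0,-z_{n-1})$ up to $O(\mu^{31})$, so that
\begin{equation}\label{a11}
a_{11}(v-v_*)\approx\mu^{\gamma+2}.
\end{equation}
We have $\int S_n\,dv\lesssim r^2G^2\mu^{1-\gamma}/\ell$, and the reverse inequality holds when $|x-(0,Y_n(t))|\leq\frac12\mu^{31}$. Hence, on $\cT_n^4$ and for some $c_1>0$,
\begin{equation}\label{screen}
\nu^S\lesssim G^2\mu^{-29},\qquad\nu^S\gtrsim G^2\mu^{-29}\ \mbox{ if }|\tau-2+\sigma|\leq c_1\mu^{29}.
\end{equation}

\begin{prop}\label{upper}
For $n_0\leq n\leq N$, on $\cT_n^3$ and for $\tau\leq3$, we have
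\begin{equation}\label{U}
f_n\leq r^3\ \mbox{ if }|w|\geq\frac G\mu,\qquad\qquad f_n\leq\frac{\theta M}{\mu G}\ \mbox{ if }|\tau-2|\leq\frac\sigma2 .
\end{equation}
\end{prop}
The proof is an induction in time, based on two lemmas.
\begin{lem}\label{rates}
Assume that \eqref{U} holds at all levels for $t\leq t_*$. Then on $\cT_n^4$, for $t\leq\min(t_*+\delta,3\mu)$,
\begin{equation}\label{nu}
\nu^0\lesssim\mu^{62},\qquad\nu^+\lesssim\mu^{\gamma-28},\qquad\nu^-\lesssim\mu^{\gamma-58}.
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{rates}]
Let $\rho_m=\int f_m\mathbf 1_{\cT_m^3}\,dv$ for $|m-n|\leq1$ and $t\leq\min(t_*,3\mu)$. By Lemma \ref{loc} i), \eqref{disc} and the first bound in \eqref{U},
$$
\rho_m\lesssim M_m\cdot\frac{r_mG}\mu\cdot\varepsilon^2\approx\mu^{-59}r_m^2 .
$$
In $\nu^0$ the relative velocity is $O(\varepsilon)$, by \eqref{disc}. Therefore $\nu^0\lesssim\mu^{-58}\varepsilon^{\gamma+2}=\mu^{62}$. The bound on $\nu^-$ follows from \eqref{a11} and $r_{n-1}=r/\mu$.

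On $I^+$ we have $|\tau_{n+1}-2|=2|\tau-1|\leq\sigma_{n+1}/4$. So the second bound in \eqref{U} applies to $f_{n+1}$, and the disc \eqref{disc} of level $n+1$ has radius $\approx\varepsilon\mu$. Thus
$$
\rho_{n+1}\lesssim\frac{\theta M_{n+1}}{\mu G}\cdot\frac{r_{n+1}G}{\mu}\cdot(\varepsilon\mu)^2\approx\mu^{-31}r^2 .
$$
With \eqref{a11}, this gives the bound on $\nu^+$.
\end{proof}
Integrating over $I^+$, $I^-$ and $I^S$, and recalling that $\gamma+2>0$, we get along any path in $\cT_n^4$
\begin{equation}\label{doses}
\int\nu^+d\tau\lesssim\mu^{\gamma+2},\qquad\int\nu^-d\tau\lesssim\mu^2G^2,\qquad\int\nu^Sd\tau\lesssim G^2 .
\end{equation}
Set $\tau_1=2-2\sigma$ and $\tau_2=2-\sigma/2$. Then $I^+\subset(0,\tau_1)$, $I^S\subset(\tau_1,\tau_2)$ and $I^-\subset(\tau_2,3)$.

\begin{lem}\label{paths}
Consider a path issued from $\cT_n^3$ with $\bar\tau\leq3$, and assume that \eqref{nu} holds for $\tau\leq\bar\tau$. Then w.o.p.
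\begin{equation}\label{wbound}
\sup_\tau|w(\tau)-\bar w|\leq G/(2\mu).
\end{equation}
If moreover $|\bar\tau-2|\leq\sigma/2$ and $|\bar w|\leq G/\mu$, the following hold.
\begin{enumerate}
\item[i)] $\Pp(|\xi(\tau_1)|\leq3\theta)\lesssim\theta/G$. If $|\bar y|\leq1$ and $|\bar w|\leq G$, then $\Pp(|\xi(\tau_1)|\leq\theta/2)\gtrsim\theta/G$.
\item[ii)] W.o.p., $\eta(\tau_1)=\bar y+O(\mu^{10})$, the bracket of $\eta$ over $[0,\tau_1]$ is at most $1$, and
$$
|\xi(\tau)-\xi(\tau_1)|\leq\mu^{10},\qquad|\eta(\tau)-\eta(\tau_1)|\leq\mu^{-1/2}\qquad\mbox{for }0\leq\tau\leq\tau_1 .
$$
\item[iii)] Let $|\bar y|\leq1$. W.o.p., if $|\xi(\tau_1)|\leq3\theta$, then the path satisfies $|y_{n+1}|\leq h_{n+1}/4$ for all $\tau\in I^+$.
\end{enumerate}
\end{lem}
\begin{proof}[Proof of Lemma \ref{paths}]
By \eqref{split}, \eqref{nu} and \eqref{doses}, the total bracket of $w$ is w.o.p. $O(G^2)$. So \eqref{wbound} follows from Lemma \ref{mart} a). Under the additional assumptions, $|w|\leq2G/\mu$ along the path. Since $\sigma G/\mu=\mu^{10}$, we get $y(\tau_1)=\bar y+O(\mu^{10})$, and then w.o.p.
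\begin{equation}\label{attau1}
\eta(\tau_1)=\bar y+O(\mu^{10}),\qquad\xi(\tau_1)=\bar y-w(\tau_1)+O(\mu^{10}).
\end{equation}

i) Over $[\tau_2,\bar\tau]$ the bracket of $w$ is $O(\mu^2G^2)$. Hence $|w(\tau_2)-\bar w|\leq G$ w.o.p. Let $\Gamma$ be the integral of $\nu^S$ along the free trajectory through the starting point. This number is deterministic, and $\Gamma\approx G^2$ by \eqref{screen}. The function $\nu^S$ has Lipschitz constant at most $\mu^{-C}$. By \eqref{straight} with $k$ large, the bracket of $w$ over $[\tau_1,\tau_2]$ is therefore w.o.p. $\Gamma+O(\mu^{62})$. We apply Lemma \ref{mart} b) to the increments of $w$ from $\tau_2$ down to $\tau_1$. This gives a Brownian motion $\sB$, independent of $w(\tau_2)$, such that w.o.p.
$$w(\tau_1)=w(\tau_2)+\sB(\Gamma)+O(\mu^{10}).$$
Since $\mu^{10}=\mu\theta$, we conclude from \eqref{attau1} that w.o.p.
$$
\xi(\tau_1)=\bar y-w(\tau_2)-\sB(\Gamma)+O(\mu\theta).
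$$
The Gaussian variable $\sB(\Gamma)$ has a density which is $\lesssim1/G$ everywhere and $\gtrsim1/G$ on $[-3G,3G]$. Conditioning on $w(\tau_2)$ proves i).

ii) By \eqref{brackets}--\eqref{doses}, the brackets of $\xi$ and $\eta$ over $[0,\tau_1]$ are w.o.p. $O(\mu^{60})$ and $O(\mu^{\gamma+2})$. We conclude by Lemma \ref{mart} a) and \eqref{attau1}.

iii) We have $y=\xi+(\tau-1)(\eta-\xi)$. By ii), $|y|\leq4\theta$ on $I^+$. Hence $|y_{n+1}|=4|y|/\mu\leq16\mu^8\leq h_{n+1}/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
The bounds hold at $t=0$. Assume that they hold at all levels for $t\leq t_*$, and take a point of $\cT_n^3$ with $t\leq\min(t_*+\delta,3\mu)$. By Lemma \ref{rates}, we may use Lemma \ref{paths}.

If $|\bar w|\geq G/\mu$, then \eqref{wbound} gives $|w(0)|>3/\mu$ w.o.p. So the path ends outside the support of the beam, and $f_n$ is negligible by \eqref{rep}. Both bounds in \eqref{U} hold at such a point. If $|\bar w|\leq G/\mu$ and $|\bar\tau-2|\leq\sigma/2$, then \eqref{rep} and Lemma \ref{paths} i), ii) give
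$$
f_n\leq2M\,\Pp(|\xi(0)|\leq2\theta)+\mbox{negligible}\leq\frac{C\theta M}G\leq\frac{\theta M}{\mu G}.
$$
Thus \eqref{U} holds for $t\leq t_*+\delta$. No constant depends on $t_*$, so the induction closes.
\end{proof}
From now on, \eqref{nu} and Lemma \ref{paths} are available for all $\tau\leq3$.

\subsection{The solution which keeps its slits}
\begin{prop}\label{empty}
Let $\lambda=0$. For $n_0\leq n\leq N$,
\begin{equation}\label{E}
f_n\leq r^3\quad\mbox{on}\quad\cT_n^3\cap\big\{|\tau-2|\leq\sigma/2,\ |y|\leq h/2\big\}.
\end{equation}
\end{prop}
\begin{proof}[Proof of Proposition \ref{empty}]
We argue by downward induction, starting from $f_{N+1}=0$. Assume \eqref{E} at level $n+1$, and take a point of the set in \eqref{E}. By \eqref{U} we may suppose that $|\bar w|\leq G/\mu$.

Consider the event $|\xi(0)|\leq2\theta$, outside which $P_n^0(0,\sx_0,\sv_0)=0$. By Lemma \ref{paths} ii) and iii), on this event the path w.o.p. satisfies $|y_{n+1}|\leq h_{n+1}/4$ throughout $I^+$. The induction hypothesis then gives $\nu^+=O(\mu^\infty)$ along the path. So the bracket of $\eta$ over $[0,\tau_1]$ is $O(\mu^{62})$. By Lemma \ref{mart} a), the probability that the bracket is this small while $|\eta(0)-\eta(\tau_1)|\geq\mu^{10}$ is negligible. Hence, w.o.p. on our event,
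$$
|\eta(0)|\leq|\bar y|+O(\mu^{10})<h .
$$
The path ends in the slit. Thus $P_n^0(0,\sx_0,\sv_0)=0$ w.o.p., and $f_n$ is negligible by \eqref{rep}.
\end{proof}

\subsection{The solution whose slits are filled}
\begin{prop}\label{full}
Let $\lambda=1$. For $n_0\leq n\leq N$,
\begin{equation}\label{F}
f_n\geq\mu^8\,\frac{\theta M}G\quad\mbox{on}\quad\cT_n^{1/2}\cap\big\{|\tau-2|\leq\sigma/2,\ |y|\leq h/2,\ |w|\leq G\big\}.
\end{equation}
\end{prop}
\begin{proof}[Proof of Proposition \ref{full}]
Take a point of this set, and consider the event
$$
\mathcal E=\big\{|\xi(\tau_1)|\leq\theta/2,\ |\eta(\tau_1)|\leq1\big\}.
$$
It depends only on the path over $[\tau_1,\bar\tau]$. By Lemma \ref{paths} i) and ii), $\Pp(\mathcal E)\gtrsim\theta/G$. By \eqref{straight} and Lemma \ref{paths} ii), w.o.p. on $\mathcal E$ the first four cut-offs in the definition of the beam are equal to $1$ at $(0,\sx_0,\sv_0)$. For $n=N$ there is no slit, so \eqref{rep} gives $f_N\gtrsim\theta M/G$, and \eqref{F} follows.

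Let now $n<N$, and assume \eqref{F} at level $n+1$. By \eqref{rep}, it is enough to prove that
\begin{equation}\label{goal}
\Pp\big(\mathcal E,\ |\eta(0)|\geq2h\big)\gtrsim\mu^7\,\Pp(\mathcal E).
\end{equation}
Denote by $\mathsf T$ the bracket of $\eta$ over $[0,\tau_1]$.\\

\noindent{\sf Claim:} For some $c_2>0$, we have $T_0:=c_2\mu^{13}\leq\mathsf T\leq1$ w.o.p. on $\mathcal E$.

The upper bound is in Lemma \ref{paths} ii). For the lower bound, let $(t,x)$ satisfy
\begin{equation}\label{core}
|\tau_{n+1}-2|\leq\frac{\sigma_{n+1}}2,\qquad|y_{n+1}|\leq\frac{h_{n+1}}2,\qquad|x'-X_{n+1}(t)|\leq c_3\mu^{32}.
\end{equation}
Here $|\omega_{n+1}|\approx1/\mu$. If $c_3$ is small, \eqref{pos} shows that $|q_{n+1}|\leq\varepsilon_{n+1}/2$ implies $|p_{n+1}|\leq\ell_{n+1}/2$. So the induction hypothesis applies to all $v$ with $|q_{n+1}|\leq\varepsilon_{n+1}/2$ and $|w_{n+1}|\leq G_{n+1}$. By \eqref{disc},
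$$
\rho_{n+1}(t,x)\gtrsim\mu^8\frac{\theta M_{n+1}}G\cdot r_{n+1}G\cdot(\varepsilon\mu)^2\approx\mu^{-21}r^2 .
$$
On $I^+$ we have $|\omega|\leq2$, so by \eqref{pos} the path satisfies $|x'-X_n(t)|\lesssim\mu^{33}$. By \eqref{cross} and Lemma \ref{paths} iii), there is $c_4>0$ such that, w.o.p. on $\mathcal E$, the path satisfies \eqref{core} with halved right hand sides for $|\tau-1|\leq c_4\mu^{30}$. This margin absorbs the effect of $J$. By \eqref{a11}, $\nu^+\gtrsim\mu^{\gamma-18}$ on that interval. Thus $\mathsf T\gtrsim\mu^{\gamma+12}\geq\mu^{13}$, and the claim is proved.\\

By Lemma \ref{mart} b), $\eta(0)=\eta(\tau_1)+\sB(\mathsf T)$, where $\sB$ is a Brownian motion independent of the path over $[\tau_1,\bar\tau]$. Set
$$
\mathsf T'=\min(\max(\mathsf T,T_0),1),\qquad\zeta=\eta(\tau_1)+\sB(\mathsf T').
$$
By the claim, $\zeta=\eta(0)$ w.o.p. on $\mathcal E$. The process $\mathbf 1_{\mathcal E}|\eta(\tau_1)+\sB|$ is a submartingale, and $\mathsf T'\geq T_0$ is a bounded stopping time. Hence
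$$
\E\big[\mathbf 1_{\mathcal E}|\zeta|\big]\geq\E\big[\mathbf 1_{\mathcal E}|\eta(\tau_1)+\sB(T_0)|\big]\geq\sqrt{2T_0/\pi}\;\Pp(\mathcal E)\approx\mu^{13/2}\,\Pp(\mathcal E).
$$
On the other hand, $|\zeta|\leq1+\sup_{[0,1]}|\sB|$ on $\mathcal E$, and this supremum has Gaussian tails. Therefore
$$
\E\big[\mathbf 1_{\mathcal E}|\zeta|\big]\leq2h\,\Pp(\mathcal E)+\mu^{-1/2}\,\Pp\big(\mathcal E,\ |\zeta|\geq2h\big)+\mbox{negligible}.
$$
Since $h=\mu^7$ and $\Pp(\mathcal E)\gtrsim\mu^{25}$, these two inequalities give \eqref{goal}.
\end{proof}

\subsection{Non uniqueness}
\begin{proof}[Proof of Theorem \ref{Main}]
Fix $n_0$ large, and let $f_0$ be given by \eqref{data}. Assertion 1) is Lemma \ref{datalem}. Write $f^{N,\lambda}$ for the approximate solution with datum $F_N^\lambda$, and consider the points
$$
Z_n=\big(2\mu_n,\ (0,X_n(2\mu_n)),\ (0,u_n)\big),\qquad n\geq n_0 .
$$
At $Z_n$ we have $\tau=2$ and $p=q=y=w=0$. By \eqref{size}, this point lies outside $\cT_{n\pm1}^3$, and $S_n(Z_n)=0$. Lemma \ref{loc} and Propositions \ref{empty} and \ref{full} give, for $n_0\leq n\leq N$,
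\begin{equation}\label{gap}
f^{N,0}(Z_n)\leq r_n^2,\qquad f^{N,1}(Z_n)\geq\mu^8\,\frac{\theta M}G\geq r_n .
\end{equation}
By Lemma \ref{datalem} and Proposition \ref{limit}, subsequences of $f^{N,0}$ and $f^{N,1}$ converge to classical solutions $f^{(0)}$ and $f^{(1)}$ with the same datum $f_0$. They satisfy
$$f^{(0)}(Z_n)\leq r_n^2<r_n\leq f^{(1)}(Z_n)\quad\mbox{for all }n\geq n_0.$$
Since the times $2\mu_n$ tend to $0$, this proves assertion 3).

For fixed $N$, the function $f^{N,\lambda}$ depends continuously on $\lambda$. Indeed, on each of the finitely many time steps of length $\delta$, the coefficients $\sA^{1/2}$ and $\sfc$ depend continuously in $C^1$ on the solution at the earlier steps, and \eqref{FK} depends continuously on the coefficients and on the datum. Let $\kappa\in[r_{n_0}^2,r_{n_0}]$. By \eqref{gap}, there is $\lambda_N\in[0,1]$ such that $f^{N,\lambda_N}(Z_{n_0})=\kappa$. Proposition \ref{limit} now yields a classical solution with datum $f_0$ which takes the value $\kappa$ at $Z_{n_0}$, and which is $C^\infty$ for $t>0$ if $\gamma<0$. Different values of $\kappa$ give different solutions. This proves assertion 2).
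\end{proof}

\end{document}
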